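\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\1{\mathbf{1}}
\newcommand\CC{\mathcal{C}}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\re{Re}

\begin{document}

\title[H\"older continuity for Coulomb friction]{H\"older continuity for the Signorini problem with arbitrarily large Coulomb friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns a three-dimensional isotropic elastic body in unilateral contact with a rigid obstacle, subject to Coulomb's law of friction.

We show that every finite energy solution is H\"older continuous up to the contact surface, has more than one derivative in $L^2$ there, and satisfies a linear a priori estimate. The friction coefficient may be any bounded continuous nonnegative function; no smallness is assumed.

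The proof combines a weighted positivity property of the Boussinesq--Cerruti kernel with a chain rule for the Cauchy transform of the friction force.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the Lam\'e system
\begin{equation}\label{eqn:lame}
-\Div\sigma(u)=f\text{ in }\Omega,\qquad \sigma(u)=\lambda(\Div u)I+\mu(\nabla u+\nabla u^T),
\end{equation}
where $\Omega\subset\R^3$ is a bounded Lipschitz domain and $\lambda\geq0$, $\mu>0$ are constants. We take $u\in H^1(\Omega)$ and $f\in L^2(\Omega)$, so that Green's formula defines the traction $\sigma(u)n\in H^{-1/2}(\partial\Omega)$. Here $n$ is the outward unit normal.

The body may touch an obstacle along a relatively open $C^\infty$ piece $\Gamma$ of $\partial\Omega$. On $\Gamma$ we are given an initial gap $\psi$, a tangential reference displacement $g$, and a friction coefficient $F\geq0$. We write
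\begin{equation*}
\sigma(u)n=\tau-pn,\qquad w=\psi-u\cdot n,\qquad v=u_T-g,
\end{equation*}
where $\tau$ and $u_T$ are the tangential parts of the traction and of $u$. Thus $p$ is the pressure, $w$ is the gap and $v$ is the slip. The boundary conditions are Signorini's condition
\begin{equation}\label{eqn:signorini}
p\geq0,\qquad w\geq0\text{ a.e.},\qquad w=0\quad p\text{-a.e.},
\end{equation}
and Coulomb's law
\begin{equation}\label{eqn:coulomb}
|\tau|\leq Fp,\qquad \tau=-F\frac{v}{|v|}\,p\quad\text{on }\{v\neq0\}.
\end{equation}
In particular, $p$ and $\tau$ are measures. A nonnegative measure in $H^{-1/2}_{loc}$ vanishes on sets of $H^{1/2}$-capacity zero, so $p$-almost every point is a Lebesgue point of the trace of $u$; see \cite[Chapter~6]{AH}. This gives a meaning to \eqref{eqn:signorini} and \eqref{eqn:coulomb}, which are the pointwise form of the usual variational inequality.

We call $u\in H^1(\Omega)$ a \emph{weak solution} if \eqref{eqn:lame}--\eqref{eqn:coulomb} hold. Our results are local, and nothing is required on $\partial\Omega\setminus\Gamma$.

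\subsection{The history of the problem}

When $F=0$, the problem is one of convex minimization, and was solved by Fichera \cite{Fic}. Its regularity theory is well developed. Kinderlehrer \cite{Kin} and Schumann \cite{Sch} proved H\"older continuity of the gradient, in two and in higher dimensions respectively. The optimal $C^{1,1/2}$ regularity is due to Andersson \cite{And}. R\"uland and Shi \cite{RS} gave another approach, by reduction to the scalar obstacle problem for the half-Laplacian.

The problem with Coulomb friction was formulated by Duvaut and Lions \cite{DL}. It is neither variational nor monotone, because the threshold $Fp$ is part of the unknown traction. In consequence, a difference quotient argument produces an error of top order with a factor of $F$. For small $F$ this error can be absorbed. Ne\v{c}as, Jaru\v{s}ek and Haslinger \cite{NJH}, Jaru\v{s}ek \cite{Jar}, and Eck and Jaru\v{s}ek \cite{EJ} used this to construct solutions with up to half a derivative beyond the energy space; see also \cite{EJK}. In three dimensions, such a gain does not imply continuity.

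For large $F$, the closest earlier work is that of Ballard and Iurlano \cite{BI}. In two dimensions, they proved existence for every friction coefficient if the body is isotropic, and showed that existence can fail if it is not. We know of no regularity theorem for the three-dimensional problem with large friction, not even local boundedness of solutions.

\subsection{The main result}

The following theorem removes the restriction on the size of $F$.

\begin{thm}\label{thm:main}
Let $0<\gamma\leq1/2$ and $F_*<\infty$. There is an $\alpha>0$, depending only on $\gamma$, $F_*$ and $\lambda/\mu$, for which the following is true.

Let $F:\Gamma\to[0,F_*]$ be continuous and let $x_0\in\Gamma$. Then there are a ball $B$ centered at $x_0$ and a constant $C$ such that, whenever $f\in L^2(\Omega)$ and $\psi$, $g\in C^\gamma(\Gamma)$, every weak solution satisfies
\begin{multline*}
\|u\|_{C^\alpha(\overline\Omega\cap B)}+\|u\|_{H^{1+\alpha}(\Omega\cap B)}+\sup_{x,r}\frac{p(B\cap B(x,r))}{r^{1+\alpha}}
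\\\leq C\bigl(\|u\|_{H^1(\Omega)}+\|f\|_{L^2(\Omega)}+\|\psi\|_{C^\gamma(\Gamma)}+\|g\|_{C^\gamma(\Gamma)}\bigr).
\end{multline*}
\end{thm}

The theorem applies to all weak solutions, and not only to those produced by some approximation scheme. It shows that the contact set $\{w=0\}$ and the stick set $\{v=0\}$ are relatively closed. It also shows that a family of solutions with bounded energy and data is precompact near $x_0$, both uniformly and in $H^1$.

In the time discretization of quasistatic friction, $g$ is the tangential displacement at the preceding step. Since $g$ need only be H\"older continuous, the theorem may be applied inductively at every step.

We do not determine the best exponent $\alpha$, and we do not discuss existence. The assumption $\lambda\geq0$ means that the Poisson ratio is nonnegative; our proof does not cover negative Poisson ratios.

\subsection{Remarks on the method}

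We prove that $p(B(x,r))/r$ decays like a power of $r$. Coulomb's law is not preserved when a constant is subtracted from $v$. We must therefore distinguish, at each scale, whether or not the mean slip is large compared with the oscillation of the solution.

If it is not, we test the contact conditions against the displacement multiplied by the fundamental matrix of the half-space. The idea of positivity with a fundamental solution as weight is Maz'ya's \cite{Maz}. It was applied to the Lam\'e operator in the whole space in \cite{LM}, and to the fractional Laplacian in \cite{Eil}. We need, and prove, a version for the Boussinesq--Cerruti matrix.

If the mean slip is large, we regard the slip direction as a bounded measurable coefficient and freeze it. The difficulty is that $p$ might concentrate on the small set where this direction is far from its mean. To exclude this, we use the fact that the normal displacement caused by $\tau$ is the real part of a Cauchy transform. We compose this transform with holomorphic functions, in the spirit of the theory of generalized analytic functions \cite{Vek}.

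In both cases we obtain a bound on a sum over scales. This yields geometric decay, as in Widman's hole-filling argument \cite{Wid}.

\subsection{Outline}

Section~\ref{sec:dfn} introduces a system of integral relations in the plane, and states the corresponding regularity result, Theorem~\ref{thm:flat}. The weighted inequality is proven in Section~\ref{sec:weighted}. Sections~\ref{sec:bounded} and~\ref{sec:large} treat bounded and large slip, and Section~\ref{sec:flat} combines them. In Section~\ref{sec:reduction} we deduce Theorem~\ref{thm:main}.

\section{Definitions}\label{sec:dfn}

Until Section~\ref{sec:reduction} we work in $\R^2=\C$. We write $B_r=B(0,r)$, $\hat x=x/|x|$ and $|\nabla|=(-\Delta)^{1/2}$. We set
\begin{equation*}
\beta=\frac{\mu}{\lambda+2\mu}\in(0,1/2],\qquad c=2(1-\beta)\in[1,2).
\end{equation*}
Unless otherwise indicated, constants $C$ and those implicit in $\lesssim$ and $O(\cdot)$ depend only on $\beta$, $\gamma$ and $F_*$. The abbreviation ``a.e.''\ alone refers to Lebesgue measure.

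The Boussinesq--Cerruti matrix acts on $(\tau,p)\in\R^2\times\R$ by
\begin{equation*}
K(x)(\tau,p)=\frac1{2\pi|x|}\bigl(\tau+(c-1)(\hat x\cdot\tau)\hat x-\beta p\hat x,\ p+\beta\,\hat x\cdot\tau\bigr).
\end{equation*}
For a compactly supported measure $t=(\tau,p)$, let $Kt=K*t$ and $Gp=(2\pi|x|)^{-1}*p$. We say that $t$ has finite energy if $\int G|t|\,d|t|<\infty$. In that case $Kt$ converges absolutely both a.e.\ and $|t|$-a.e. With $\Pi=\nabla\Delta^{-1}\Div$, we have
\begin{equation}\label{eqn:K}
Kt=\bigl(|\nabla|^{-1}(c-(c-1)\Pi)\tau-\beta\nabla\Delta^{-1}p,\ |\nabla|^{-1}p+\beta\Delta^{-1}\Div\tau\bigr).
\end{equation}

Three elementary facts will be used. First, let $\eta_\delta$ be a standard mollifier. If $|x'-x|\leq\delta$, then $(\eta_\delta*|\cdot|^{-1})(x'-y)\lesssim|x-y|^{-1}$. By dominated convergence,
\begin{equation}\label{eqn:mollify}
\lim_{\delta\to0}\sup_{|x'-x|\leq\delta}|\eta_\delta*Kt(x')-Kt(x)|=0\quad\text{if }G|t|(x)<\infty.
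\end{equation}
The same holds for any smooth kernel that is homogeneous of degree $-1$.

Second, the Fourier symbol of $K$ is Hermitian, with eigenvalues $c$ and $1\pm\beta$ on the unit circle. So if $t$ has finite energy, then
\begin{equation}\label{eqn:coercive}
\int Kt\cdot dt\geq\frac12\int Gp\,dp.
\end{equation}

Third, if $p\geq0$, then
\begin{equation}\label{eqn:maximum}
Gp\leq\Lambda\quad p\text{-a.e.}\qquad\text{implies}\qquad Gp\leq2\Lambda\text{ everywhere.}
\end{equation}
Indeed, $Gp\leq\Lambda$ on the support of $p$ by lower semicontinuity, and $Gp(x)\leq2Gp(x')$ if $x'$ is a point of the support nearest to $x$.

\begin{dfn}
A \emph{contact system} in a disc $D$ consists of a compactly supported measure $t=(\tau,p)$ of finite energy with $p\geq0$ and $|\tau|\leq F_*p$, a function $R=(R_T,R_3)\in C^\gamma(D;\R^2\times\R)$, and a continuous function $F:D\to[0,F_*]$, such that
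\begin{equation*}
(v,w)=Kt+R
\end{equation*}
satisfies \eqref{eqn:signorini} and \eqref{eqn:coulomb} in $D$.
\end{dfn}

We write $[R]_\gamma$ for the H\"older seminorm of $R$ on $D$. Most of the paper is devoted to the following result.

\begin{thm}\label{thm:flat}
There is an $\alpha\in(0,\gamma)$, depending only on $\beta$, $\gamma$ and $F_*$, such that every contact system in $D$ satisfies
\begin{equation*}
p(B(x,r))\leq C\bigl(p(\R^2)+[R]_\gamma\bigr)r^{1+\alpha}
\end{equation*}
for all $r>0$ and all $x$ in a compact set $D'\subset D$. Here $C$ also depends on $D$, $D'$ and $F$.
\end{thm}

We measure the pressure at scale $r$ by
\begin{equation*}
N(x,r)=\int\frac{r}{(r+|x-y|)^2}\,dp(y).
\end{equation*}
Contact systems are preserved by multiplying $t$ and $R$ by a positive constant. They are also preserved by replacing $t$, $R$ and $F$ with $r^{-1}t(x+r\,\cdot\,)$, $R(x+r\,\cdot\,)$ and $F(x+r\,\cdot\,)$. After this change of scale, the new $N(0,\rho)$ equals the old $N(x,\rho r)$.

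Let $0<\varepsilon\leq1/2$. A contact system in $B_5$ is \emph{$\varepsilon$-normalized} if
\begin{equation*}
N(0,1)\leq1,\qquad [R]_\gamma\leq\varepsilon,\qquad \sup_{B_5}F-\inf_{B_5}F\leq\varepsilon.
\end{equation*}
For such a system we put
\begin{equation*}
U=G(\1_{B_5}p),\qquad (v_0,w_0)=R(0)+K(\1_{\R^2\setminus B_5}t)(0).
\end{equation*}
Then $p(B_5)+\|U\|_{L^{3/2}(B_5)}\lesssim1$. Since $|\nabla K(x)|\lesssim|x|^{-2}$,
\begin{equation}\label{eqn:local}
(v,w)=K(\1_{B_5}t)+(v_0,w_0)+O(1)\text{ in }B_4,\qquad w_0\geq-C.
\end{equation}
The bound on $w_0$ follows by averaging $w\geq0$ over $B_1$. There is no bound on the mean slip $v_0$.

\section{Weighted positivity of the Boussinesq--Cerruti matrix}\label{sec:weighted}

The contact conditions play no role in this section. Let $t=(\tau,p)$ be a compactly supported measure with
\begin{equation}\label{eqn:finite}
\iint\frac{d|t|(x)\,d|t|(y)}{|x|\,|x-y|}<\infty.
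\end{equation}
Write $Kt=(V,W)$. Define a measure $b=(b_T,b_3)$ by $db(x)=K(-x)\,dt(x)$, so that $b(\R^2)=(V(0),W(0))$. Let
\begin{equation*}
W^\natural(x)=\frac{|x|}{2\pi}\int_{|y|>|x|}\frac{W(y)}{|y|^3}\,dy,
\end{equation*}
which is an average of $W$. Finally, let
\begin{gather*}
Q_1=\int V\cdot db_T,\qquad Q_2=\int\frac{W-W^\natural}{2\pi|x|}\,dp,\qquad Q_3=\int W\,db_3,\\
S=Q_1+2Q_2-\tfrac12|V(0)|^2.
\end{gather*}

\begin{lem}\label{lem:weighted}
If \eqref{eqn:finite} holds, then
\begin{equation*}
\int_0^\infty N(0,\rho)^2\,\frac{d\rho}\rho\leq CS,\qquad \tfrac12W(0)^2\leq Q_3+CS.
\end{equation*}
\end{lem}

The proof occupies the rest of the section.

\subsection{Reduction to the Mellin symbol}

Each $Q_j$ is a double integral against $t\otimes t$. Its kernel is $O(|x|^{-1}|x-y|^{-1})$ and is continuous where $x\neq0$ and $x\neq y$. We may remove from $t$ a small disc about $0$ and then mollify. By dominated convergence and Fatou's lemma, it thus suffices to consider $t\in C_0^\infty(\R^2\setminus\{0\})$.

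Let $(r,\theta)$ be polar coordinates, and let $Y=(Y_T,Y_3)$ be the radial function $Y(r)=b(\{|x|>r\})$. By the fundamental theorem of calculus,
\begin{equation*}
\int Y_T\cdot db_T=\tfrac12|V(0)|^2,\qquad\int Y_3\,db_3=\tfrac12W(0)^2.
\end{equation*}
The functions $Kt-Y$ and $W-W^\natural$ are $O(\min(r,1/r))$. We may therefore evaluate $S$ and $Q_3-\frac12W(0)^2$ by Plancherel's theorem in $(\log r,\theta)$. We use radial and angular components for vectors, and we expand potentials in the functions $r^{s}e^{ik\theta}$ and densities in the functions $r^{s-1}e^{ik\theta}$, where $s=i\xi$.

The Mellin transforms of $Kt-Y$ and $W-W^\natural$ are analytic for $|\re s|<1$. They may be computed for $-1<\re s<0$, where all of our operators act on these functions by absolutely convergent integrals, and then continued to $s=i\xi\neq0$. The map from the density of $2\pi|x|b$ to $Y$ is $-1/s$ times the orthogonal projection onto circular means. As $-1/(i\xi)$ is imaginary, $Y$ does not contribute to the real part of the pairing. Hence
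\begin{equation}\label{eqn:plancherel}
S=\sum_k\int q\,\frac{d\xi}{2\pi},\qquad Q_3-\tfrac12W(0)^2=\sum_k\int q_3\,\frac{d\xi}{2\pi},
\end{equation}
where
\begin{align*}
q&=\re\bigl(V\cdot\overline{(\tau+(c-1)\tau_r\hat x+\beta p\hat x)}\bigr)+2\re\bigl((W-W^\natural)\bar p\bigr),\\
q_3&=\re\bigl(W\,\overline{(p-\beta\tau_r)}\bigr).
\end{align*}
Here and below, $\tau$, $p$, $V$, $W$ and $W^\natural$ denote the coefficients at frequency $(k,\xi)$. By reflection and complex conjugation, we may assume that $k\geq0$ and $\xi>0$.

Let $z_k=k+i\xi$ and $a_k=\arg z_k$. By the formula for the Fourier transform of a homogeneous function \cite[Chapter~IV, Section~4]{SW}, the operator $|\nabla|$ acts on scalar coefficients as multiplication by
\begin{equation*}
m_k=z_k\,\frac{\Gamma(z_k/2)\,\Gamma(\bar z_{k+1}/2)}{\Gamma(\bar z_k/2)\,\Gamma(z_{k+1}/2)}=|z_k|e^{-id_k}.
\end{equation*}
Euler's product for the Gamma function gives
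\begin{equation*}
d_k=\sum_{j\geq0}(a_{k+2j}-2a_{k+2j+1}+a_{k+2j+2}).
\end{equation*}
The sequence $a_k$ is convex, and so
\begin{equation}\label{eqn:phases}
d_k\geq0,\qquad d_k+d_{k+1}=a_k-a_{k+1},\qquad m_km_{k+1}=\bar z_kz_{k+1}.
\end{equation}
If $k\geq1$, then $\tan(a_k-a_{k+1})=\xi/(k^2+k+\xi^2)\leq1/\sqrt8$. Therefore
\begin{equation}\label{eqn:real}
\re m_k\geq0.94\,|z_k|\qquad\text{for }k\geq1.
\end{equation}
For $k=0$, we see from \eqref{eqn:phases} that
\begin{equation}\label{eqn:zero}
m_0=-i\xi e^{i(a_1+d_1)},\qquad 0\leq d_1\leq a_1,\qquad a_1+d_1\leq\pi/2.
\end{equation}

\subsection{The frequencies $k\geq1$}

Put
\begin{gather*}
z=z_k,\quad z_\pm=1\pm k+i\xi,\quad \omega=-\bar z/z,\quad P=m_{k+1},\quad M=m_{k-1},\\
B=\tfrac12-\beta\in[0,\tfrac12),\qquad A=1+B.
\end{gather*}
Then $c=A+B=A^2-B^2$, $|P|=|z_+|$, $|M|=|z_-|$ and $|1+\omega|=2\xi/|z|$. We have $Pz_-/z_+=\omega M$ by \eqref{eqn:phases}, and
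\begin{equation*}
\xi\leq|z_-|\leq|z|\leq|z_+|\leq2|z|.
\end{equation*}

For a vector $X$, let $X_\pm=(X_r\pm iX_\theta)/\sqrt2$. On these two components, $|\nabla|$ acts by $P$ and $M$. We take as unknowns $p$ and $X=|\nabla|^{-1}(c-(c-1)\Pi)\tau$. Differentiation in polar coordinates gives
\begin{equation*}
\Div X=\frac{z_+X_++z_-X_-}{\sqrt2},\qquad(\nabla\Delta^{-1}p)_\pm=\frac{p}{\sqrt2\,z_\pm}.
\end{equation*}
Now $c\tau=|\nabla|(1+2B\Pi)X$ and $\Delta^{-1}\Div\tau=-|\nabla|^{-1}\Div X$. So by \eqref{eqn:K},
\begin{gather*}
c\tau_+=APX_++B\omega MX_-,\qquad c\tau_-=AMX_-+B\bar\omega PX_+,\\
V_\pm=X_\pm-\frac{\beta p}{\sqrt2\,z_\pm},\qquad W=\frac{p-\beta\Div X}{m_k},\qquad W^\natural=0.
\end{gather*}
The components of $\tau+(c-1)\tau_r\hat x+\beta p\hat x$ are $A\tau_\pm+B\tau_\mp+\beta p/\sqrt2$. Substituting, we obtain
\begin{equation}\label{eqn:q}
q=q_0+|p|^2\re\Bigl(\frac2{m_k}-\frac{\beta^2}{2z_+}-\frac{\beta^2}{2z_-}\Bigr)+\beta\re\Bigl(\bar p\Bigl(\ell-\frac{2\Div X}{m_k}\Bigr)\Bigr),
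\end{equation}
where $\ell=(\ell_+X_++\ell_-X_-)/\sqrt2$ and
\begin{align*}
cq_0&=|X_+|^2\re\bigl(P(A^2+B^2\bar\omega)\bigr)+|X_-|^2\re\bigl(M(A^2+B^2\omega)\bigr)
\\&\qquad+AB\re\bigl(\bar X_+X_-(1+\omega)(M+\bar P)\bigr),\\
\ell_+&=1-\frac P{\bar z_+}-\frac BcP(1+\bar\omega)\Bigl(\frac B{\bar z_+}+\frac A{\bar z_-}\Bigr),\\
\ell_-&=1-\frac M{\bar z_-}-\frac BcM(1+\omega)\Bigl(\frac A{\bar z_+}+\frac B{\bar z_-}\Bigr).
\end{align*}

We estimate these terms using the norm
\begin{equation*}
\|X\|^2=|z_+||X_+|^2+\varrho|X_-|^2,\qquad
\varrho=\begin{cases}|z_-|,&k\geq2,\\ \xi^2/|z|,&k=1.\end{cases}
\end{equation*}
In both cases $\varrho\geq|z_-|^2/|z|$, and if $k\geq2$ then $\varrho\geq|z|/2$.

Consider first $q_0$. If $k=1$, then by \eqref{eqn:zero}
\begin{equation*}
\re M=\xi\sin(a_1+d_1)\geq\varrho,\qquad \re(M\omega)=\xi\sin(a_1-d_1)\geq0.
\end{equation*}
Together with \eqref{eqn:real}, this shows that for every $k\geq1$ the diagonal terms of $cq_0$ add up to at least $(0.94A^2-B^2)\|X\|^2$. Next,
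\begin{equation*}
\xi^2(|z_+|+|z_-|)^2\leq4\xi^2(|z|^2+1)\leq4|z|^2|z_+|\varrho.
\end{equation*}
For $k\geq2$, the last inequality holds because $|z_+||z_-|\geq|z|^2-1$ and $\xi^2\leq|z|^2-4$. For $k=1$, it holds because $|z||z_+|\geq2+\xi^2$. Thus the mixed term of $cq_0$ has modulus at most $2AB\|X\|^2$, and
\begin{equation}\label{eqn:q0}
q_0\geq\frac{0.94-0.12B-2.06B^2}{1+2B}\|X\|^2\geq(0.88-1.5B)\|X\|^2.
\end{equation}
The second inequality amounts to $0.06-0.38B+0.94B^2\geq0$, and this quadratic has negative discriminant.

Consider next $\ell$. We have $|\ell_+|\leq2+2B(B+2A)/c\leq2+4B$ and $|\ell_-|\leq|1-M/\bar z_-|+2B\xi/|z|$. The number $|1-M/\bar z_-|$ is always at most $2$. If $k=1$, it is at most $2\sin a_1=2\xi/|z|$ by \eqref{eqn:zero}. In either case $(|z|/\varrho)^{1/2}|\ell_-|\leq2\sqrt2+2B$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:cross}
|z|^{1/2}|\ell|\leq(\sqrt6+\sqrt{10}B)\|X\|,\qquad|\Div X|^2\leq\tfrac32|z|\,\|X\|^2.
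\end{equation}

Since $\re z_-\leq0$, the coefficient of $|p|^2$ in \eqref{eqn:q} is at least $(1.88-1/8)/|z|$. Also, $\beta(2\sqrt6+\sqrt{10}B)\leq2.45-3.3B$. So by \eqref{eqn:q0} and \eqref{eqn:cross},
\begin{equation*}
q\geq(0.88-1.5B)\|X\|^2+1.75\frac{|p|^2}{|z|}-(2.45-3.3B)\|X\|\frac{|p|}{|z|^{1/2}}.
\end{equation*}
For $0\leq B\leq1/2$,
\begin{equation*}
(2.45-3.3B)^2\leq6.01-10.7B<6.16-10.5B=4\cdot1.75\,(0.88-1.5B).
\end{equation*}
Hence $\|X\|^2+|p|^2/|z|\lesssim q$. Finally, $|\tau_\pm|\lesssim|z|^{1/2}\|X\|$. With \eqref{eqn:cross} and the formula for $W$, this gives $|q_3|\lesssim q$.

\subsection{The frequency $k=0$}

Now radial fields are gradients and angular fields are divergence free. By \eqref{eqn:K},
\begin{equation*}
V_r=\frac{\tau_r}{m_1}-\frac{\beta p}{z_1},\qquad V_\theta=\frac{c\tau_\theta}{m_1},\qquad W=\frac p{m_0}+\frac{\beta\tau_r}{i\xi}.
\end{equation*}
Moreover $W^\natural=W/\bar z_1$, so by \eqref{eqn:phases} we have $W-W^\natural=p/\bar m_1-\beta\tau_r/\bar z_1$. Therefore
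\begin{equation*}
|z_1|q\geq0.94c|\tau|^2+(1.88-\beta^2)|p|^2-\beta(c+3)|\tau||p|.
\end{equation*}
Since $c\geq1$ and $\beta(c+3)\leq2$, it follows that $(|\tau|^2+|p|^2)/|z_1|\lesssim q$.

By \eqref{eqn:zero}, $W$ differs from $(p-\beta\tau_r)/(-i\xi)$ by at most $2|p|/|z_1|$. That leading term does not contribute to $q_3$, so again $|q_3|\lesssim q$.

The second inequality of Lemma~\ref{lem:weighted} now follows from \eqref{eqn:plancherel}. For the first, observe that $N(0,\cdot)$ is the convolution, in the variable $\log r$, of the circular mean of $rp$ with a fixed Schwartz function. Its squared norm in $L^2(d\rho/\rho)$ is thus at most $C\int|p|^2|z_1|^{-1}\,d\xi$, taken at $k=0$. This is at most $CS$, and the lemma is proven.

\section{Estimates for bounded slip}\label{sec:bounded}

In this section and the next we fix an $\varepsilon$-normalized contact system. We also fix $\chi\in C_0^\infty(B_3)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_2$.

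The case of small friction is elementary, and we dispose of it first.

\begin{lem}\label{lem:small}
If $\inf_{B_5}F<1/2$, then $\int_0^1N(0,\rho)\,d\rho/\rho\leq C$.
\end{lem}

\begin{proof}
We have $\beta F\leq1/2$ in $B_5$, so the third component of $K(\1_{B_5}t)$ is at least $U/2$. Since $w=0$ $p$-a.e., \eqref{eqn:local} gives $U\leq C$ $p$-a.e.\ in $B_4$. By \eqref{eqn:maximum}, $G(\1_{B_4}p)(0)\leq C$. The integral in question equals $\int|y|^{-1}(1+|y|)^{-1}\,dp(y)$, and so is bounded.
\end{proof}

The next lemma is an energy estimate. The mean slip enters it only through the net friction force on a superlevel set of $U$.

\begin{lem}\label{lem:energy}
For every $\Lambda\geq0$,
\begin{equation*}
\int_{B_1}U\,dp\lesssim1+\Lambda+|v_0|\,\biggl|\int_{\{U>\Lambda\}}\chi^2\,d\tau\biggr|.
\end{equation*}
In particular, $\int_{B_1}U\,dp\lesssim1+|v_0|$.
\end{lem}

\begin{proof}
Write $\1_{B_5}t=t'+t''$, where $t'=(\tau',p')$ is the part carried by $\{U>\Lambda\}$. By \eqref{eqn:maximum}, $|Kt''|\lesssim Gp''\leq2\Lambda$. The contact conditions imply that $(v,w)\cdot t$ is a nonpositive measure in $B_5$. So by \eqref{eqn:local},
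\begin{equation*}
0\geq\int\chi^2(v,w)\cdot dt'\geq\int\chi^2Kt'\cdot dt'+v_0\cdot\int\chi^2\,d\tau'-C(1+\Lambda).
\end{equation*}
The kernel $(\chi(x)-\chi(y))K(x-y)$ is bounded. Hence \eqref{eqn:coercive} gives
\begin{equation*}
\int\chi^2Kt'\cdot dt'\geq\frac12\int G(\chi p')\,\chi\,dp'-C.
\end{equation*}
To conclude, note that in $B_1$ we have $U\leq G(\chi p')+2\Lambda+C$, and that $\int U\,dp''\lesssim\Lambda$.
\end{proof}

We now apply Lemma~\ref{lem:weighted}. Here a lower bound on the friction coefficient is what makes the weight admissible.

\begin{lem}\label{lem:bounded}
If $F\geq1/2$ in $B_5$, then
\begin{equation*}
\int_0^1N(0,\rho)^2\,\frac{d\rho}\rho\leq C(1+|v_0|^2).
\end{equation*}
Furthermore, $w\in L^\infty_{loc}(B_5)$.
\end{lem}

\begin{proof}
Let $(V,W)=K(\1_{B_1}t)$ and $H=(H_T,H_3)=(v,w)-(V,W)$. In $B_{1/2}$ we have $[H]_\gamma\lesssim1$ and $H=(v_0,w_0)+O(1)$. In $B_1$ we have $|H-(v_0,w_0)|\lesssim1+U$.

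Since $p$ has finite energy, for a.e.\ $z\in B_{1/4}$ the measure $\1_{B_1}t$ satisfies \eqref{eqn:finite} with the origin moved to $z$. Fix such a $z$, and define $b$, $W^\natural$, $Q_j$ and $S$ accordingly. Let
\begin{equation*}
I=\int_{B_1}\frac{|H(x)-H(z)|+|x-z|^\gamma}{|x-z|}\,dp(x).
\end{equation*}
A dyadic decomposition, the Cauchy--Schwarz inequality and Lemma~\ref{lem:weighted} show that $\int_{B_1}|x-z|^{\gamma-1}\,dp\lesssim S^{1/2}$. With Lemma~\ref{lem:energy}, this yields
\begin{equation*}
I\lesssim S^{1/2}+1+|v_0|.
\end{equation*}

By Coulomb's law, for any field $e$ of unit vectors,
\begin{equation*}
v\cdot\bigl(\tau+(c-1)(e\cdot\tau)e+\beta pe\bigr)\leq(\beta-F)|v|\,p\leq0.
\end{equation*}
Thus $\int v\cdot db_T\leq0$. Since $V=v-H_T$, and $W=-H_3$ $p$-a.e.\ in $B_1$, we obtain
\begin{equation*}
Q_1\leq-H_T(z)\cdot V(z)+CI,\qquad Q_3\leq-H_3(z)W(z)+CI.
\end{equation*}

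Because $w\geq0$, we have $W(y)+H_3(z)\geq-C|y-z|^\gamma$ a.e.\ in $B_{1/2}$. Outside $B_{1/2}$ we have $W+H_3(z)\geq-|W|-C$, and the integral of $(|W(y)|+1)|y-z|^{-3}$ over that region is at most $C$. Averaging, we find that
\begin{equation*}
W^\natural(x)+H_3(z)\geq-C|x-z|^\gamma\quad\text{for }x\in B_1.
\end{equation*}
Hence $Q_2\leq CI$.

Altogether,
\begin{equation*}
S+\tfrac12|V(z)|^2\lesssim(1+|v_0|)(1+|V(z)|)+S^{1/2}.
\end{equation*}
As $S$ is finite, $S\lesssim1+|v_0|^2$. Apply the first inequality of Lemma~\ref{lem:weighted} and let $z\to0$, using Fatou's lemma. The part of $p$ outside $B_1$ contributes only $O(\rho)$ to $N(0,\rho)$, so the stated bound follows.

The second inequality of Lemma~\ref{lem:weighted} now gives $|W(z)|\lesssim1+|v_0|+|w_0|$, so $w\in L^\infty(B_{1/4})$. The system can be normalized about any other point of $B_5$, and so $w\in L^\infty_{loc}(B_5)$.
\end{proof}

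\section{Estimates for large slip}\label{sec:large}

The bound of Lemma~\ref{lem:bounded} degenerates as $|v_0|\to\infty$. This section provides a substitute. We assume throughout it that $F\geq1/2$ in $B_5$.

\subsection{Cauchy transforms}

For a complex measure $s$ with $|s|\lesssim p$, let
\begin{equation*}
\CC s(x)=\frac1{2\pi}\int\frac{ds(y)}{x-y}.
\end{equation*}
Then $\bar\partial\,\CC s=s/2$ and $|\CC s|\lesssim Gp$. If we regard $\tau$ as a complex measure, then the third component of $Kt$ is
\begin{equation*}
W=Gp+\beta\re\CC\tau.
\end{equation*}
We call a locally integrable function subharmonic if its distributional Laplacian is nonnegative.

\begin{lem}\label{lem:cauchy}
Let $\varphi=\CC s$, let $D$ be a disc and let $h\in\R$.

\textup{(a)} Suppose that $\re\varphi\leq h$ a.e.\ in $D$. If $\Psi$ is holomorphic near the half-plane $\{\re z\leq h\}$ and $\Psi'$ is bounded on that half-plane, then $\bar\partial\,\Psi(\varphi)=\frac12\Psi'(\varphi)s$ in $D$.

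\textup{(b)} Suppose that $\re\varphi$ is locally essentially bounded above in $D$, and that $\re\varphi\leq h$ $p$-a.e.\ in $D$. Then $(\re\varphi-h)_+$ is subharmonic in $D$.
\end{lem}

\begin{proof}
(a) Let $\varphi_\delta=\eta_\delta*\varphi$ and $\zeta\in C_0^\infty(D)$. For small $\delta$, the classical chain rule gives
\begin{equation*}
-\int\Psi(\varphi_\delta)\,\bar\partial\zeta=\frac12\int\eta_\delta*\bigl(\zeta\Psi'(\varphi_\delta)\bigr)\,ds.
\end{equation*}
The left side converges because $\Psi$ is Lipschitz on the half-plane. The integrand on the right is bounded, and converges $p$-a.e.\ to $\zeta\Psi'(\varphi)$ by \eqref{eqn:mollify}.

(b) Let $D'\Subset D$ be a disc and let $E_j=e^{j(\varphi-h)}$. By part (a),
\begin{equation*}
H_j=E_j-j\,\CC(\1_{D'}E_js)
\end{equation*}
is holomorphic in $D'$. Since $|E_j|\leq1$ $p$-a.e.\ in $D'$, we have $|H_j-E_j|\leq Cj\,Gp$. Therefore
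\begin{equation*}
\Bigl|\frac1j\log^+|H_j|-(\re\varphi-h)_+\Bigr|\leq\frac1j\log(1+Cj\,Gp).
\end{equation*}
The right side tends to zero in $L^1(D')$ as $j\to\infty$, and $\log^+|H_j|$ is subharmonic.
\end{proof}

Our first application is that the normal displacement is nearly subharmonic along the boundary.

\begin{lem}\label{lem:subharmonic}
If $\zeta\in C_0^\infty(B_5)$ and $\zeta\geq0$, then
\begin{equation*}
\int|\nabla|\zeta\,dp+\beta\int\nabla\zeta\cdot d\tau\leq C\varepsilon\|\Delta\zeta\|_{L^1}.
\end{equation*}
\end{lem}

\begin{proof}
Let $h=\sup_{B_5}(-R_3)$. In $B_5$ we have $W\leq h$ $p$-a.e.\ and $W\geq h-C\varepsilon$ a.e. By Lemma~\ref{lem:bounded}, $W$ is locally essentially bounded there.

Let $\{x_j\}$ be dense in $\C$, let $e_j(y)=(x_j-y)/|x_j-y|$, and let $\varphi_j=\CC(e_jp+\beta\tau)$. At each point $x$ with $Gp(x)<\infty$ we have $\re\varphi_j(x)\leq W(x)$. Letting $x_j\to x$ and using dominated convergence, we see that $W(x)=\sup_j\re\varphi_j(x)$.

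Each $(\re\varphi_j-h)_+$ is subharmonic in $B_5$ by Lemma~\ref{lem:cauchy}(b). So is their supremum $(W-h)_+$, which is an $L^1$ limit of finite maxima. This function differs from $W-h$ by at most $C\varepsilon$. Thus $-\int W\Delta\zeta\leq C\varepsilon\|\Delta\zeta\|_{L^1}$, which is the claim.
\end{proof}

\subsection{Freezing the direction of slip}

The second application of Lemma~\ref{lem:cauchy} shows that most superlevel sets of $U$ carry almost no net friction force. By Lemma~\ref{lem:energy}, the pressure then cannot concentrate where $v$ is far from $v_0$.

\begin{lem}\label{lem:freeze}
If $|v_0|\geq4$ and $e=v_0/|v_0|$, then
\begin{equation*}
\bigl|\tau+F(0)\,e\,p\bigr|(B_1)\lesssim\varepsilon+\frac1{\log|v_0|}.
\end{equation*}
\end{lem}

\begin{proof}
Let $\varphi=\beta\,\CC(\1_{B_5}\tau)$. By \eqref{eqn:local}, $\re\varphi\leq w-U+C$ in $B_4$. So in $B_4$, the function $\re\varphi$ is locally essentially bounded above, and $\re\varphi\leq C-U$ $p$-a.e. By Lemma~\ref{lem:cauchy}(b), $(\re\varphi-C)_+$ is subharmonic in $B_4$. Its $L^1$ norm is $O(1)$, and so it is $O(1)$ in $B_3$.

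We may thus choose $C_0\lesssim1$ so that $\Phi=C_0-\varphi$ satisfies, in $B_3$,
\begin{equation}\label{eqn:Phi}
\re\Phi\geq0\text{ a.e.},\qquad\re\Phi\geq1+U\quad p\text{-a.e.},\qquad|\Phi|\lesssim1+U.
\end{equation}
Let $\Lambda\geq1$. On the right half-plane, the function $z-\Lambda\log(1+z/\Lambda)$ has derivative $z/(z+\Lambda)$, of modulus at most $\min(1,|z|/\Lambda)$. The function itself is therefore bounded by $|z|^{3/2}\Lambda^{-1/2}$. Lemma~\ref{lem:cauchy}(a), tested against $\chi^2$, gives
\begin{equation*}
\biggl|\int\chi^2\frac{\Phi}{\Phi+\Lambda}\,d\tau\biggr|\lesssim\Lambda^{-1/2}\int_{B_3}|\Phi|^{3/2}\lesssim\Lambda^{-1/2}.
\end{equation*}
By \eqref{eqn:Phi}, $p$-a.e.\ in $B_3$ we also have
\begin{equation*}
\Bigl|\1_{\{U>\Lambda\}}-\frac\Phi{\Phi+\Lambda}\Bigr|\lesssim\min\Bigl(\frac{1+U}\Lambda,\frac\Lambda{1+U}\Bigr).
\end{equation*}
Both bounds are summable over $\Lambda=2^j$, the second uniformly in $U$. Hence
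\begin{equation*}
\sum_{j\geq1}\biggl|\int_{\{U>2^j\}}\chi^2\,d\tau\biggr|\lesssim1.
\end{equation*}

Among the terms with $2^j\leq|v_0|^{1/2}$, one is at most $C/\log|v_0|$. Using that level in Lemma~\ref{lem:energy}, we find that
\begin{equation*}
\int_{B_1}|v-v_0|\,dp\lesssim\int_{B_1}(1+U)\,dp\lesssim\frac{|v_0|}{\log|v_0|}.
\end{equation*}
Finally, Coulomb's law implies that $|\tau+Fep|\leq2F|v-v_0|\,p/|v_0|$, both where $v\neq0$ and where $v=0$. Since $|F-F(0)|\leq\varepsilon$, the lemma follows.
\end{proof}

\subsection{The frozen equation}

By Lemmas~\ref{lem:subharmonic} and~\ref{lem:freeze}, $p$ is nearly a subsolution for the half-Laplacian with a constant drift. That operator has a positive fundamental solution, however large the drift may be.

\begin{lem}\label{lem:large}
If $|v_0|\geq4$ and $0<\delta<1$, then
\begin{equation*}
\int_\delta^1N(0,\rho)\,\frac{d\rho}\rho\leq C+C(\delta)\Bigl(\varepsilon+\frac1{\log|v_0|}\Bigr),
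\end{equation*}
where the first constant is independent of $\delta$.
\end{lem}

\begin{proof}
Let $\kappa=\beta F(0)v_0/|v_0|$ and $L=|\nabla|-\kappa\cdot\nabla$. Taking the Fourier transform of the Poisson kernel, we see that
\begin{equation*}
E(x)=\frac1{2\pi}\int_0^\infty\frac{s\,ds}{(s^2+|x+s\kappa|^2)^{3/2}}
\end{equation*}
is a fundamental solution of $L$. It is positive, and $|\nabla^jE(x)|\lesssim|x|^{-1-j}$ for $0\leq j\leq2$.

Let $\chi_1\in C_0^\infty(B_1)$ satisfy $0\leq\chi_1\leq1$ and $\chi_1=1$ on $B_{1/2}$. Put
\begin{equation*}
h(x)=\frac{\chi_1(4x)}{(\delta^2+|x|^2)^{1/2}},\qquad\zeta=\chi_1\,(E*h).
\end{equation*}
Then $0\leq\zeta\in C_0^\infty(B_1)$, and $\|h\|_{L^1}+\|\zeta\|_{L^1}\lesssim1$. Since $h$ is supported in $B_{1/4}$, the function $(1-\chi_1)(E*h)$ is bounded in $C^2(\R^2)$ uniformly in $\delta$. Thus $L\zeta\geq h-C$. For $|x|\geq2$ we also have $|L\zeta(x)|\lesssim|x|^{-3}$.

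Since $N(0,1)\leq1$, these bounds and Lemmas~\ref{lem:subharmonic} and~\ref{lem:freeze} give
\begin{equation*}
\int h\,dp\leq C+\int L\zeta\,dp\leq C+C(\delta)\Bigl(\varepsilon+\frac1{\log|v_0|}\Bigr).
\end{equation*}
It remains to observe that
\begin{equation*}
\int_\delta^1N(0,\rho)\,\frac{d\rho}\rho\leq\int\frac{dp(y)}{(\delta+|y|)(1+|y|)}\leq\int h\,dp+C.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorem~\ref{thm:flat}}\label{sec:flat}

Let $\rho_1=4^{-1/\gamma}$. We claim that there are $\varepsilon>0$ and $\rho_0\in(0,\rho_1)$, depending only on $\beta$, $\gamma$ and $F_*$, such that every $\varepsilon$-normalized system satisfies
\begin{equation}\label{eqn:decay}
N(0,\rho)\leq1/4\quad\text{for some }\rho\in[\rho_0,\rho_1].
\end{equation}

Let $C_1$ be the larger of the constant in Lemma~\ref{lem:small} and the first constant in Lemma~\ref{lem:large}. Let $C_2$ be the constant in Lemma~\ref{lem:bounded}. Choose first $\delta$, then $\varepsilon\leq1/2$ and $v_*\geq4$, and finally $\rho_0\leq\delta$, so that
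\begin{equation*}
\frac14\log\frac{\rho_1}\delta>C_1+1,\quad C(\delta)\Bigl(\varepsilon+\frac1{\log v_*}\Bigr)\leq1,\quad\frac1{16}\log\frac{\rho_1}{\rho_0}>C_2(1+v_*^2).
\end{equation*}
Suppose that \eqref{eqn:decay} fails. If $\inf_{B_5}F<1/2$, this contradicts Lemma~\ref{lem:small}. Otherwise it contradicts Lemma~\ref{lem:large} when $|v_0|\geq v_*$, and Lemma~\ref{lem:bounded} when $|v_0|<v_*$. This proves the claim.

Now consider a contact system in $D$ with $p\neq0$. Choose $r_0>0$ so that, for every $x\in D'$, the disc $B(x,5r_0)$ lies in $D$ and $F$ oscillates by at most $\varepsilon$ on it. Fix $x\in D'$ and let
\begin{equation*}
\mathcal E(r)=N(x,r)+\varepsilon^{-1}[R]_\gamma r^\gamma.
\end{equation*}
If $r\leq r_0$, then rescaling $B(x,5r)$ to $B_5$ and dividing by $\mathcal E(r)$ produces an $\varepsilon$-normalized system. By \eqref{eqn:decay} and the choice of $\rho_1$, we have $\mathcal E(\rho r)\leq\mathcal E(r)/2$ for some $\rho\in[\rho_0,\rho_1]$.

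Iteration gives radii $r_j$ with $\rho_0\leq r_{j+1}/r_j\leq\rho_1$ and $\mathcal E(r_j)\leq2^{-j}\mathcal E(r_0)$. Define $\alpha$ by $\rho_0^\alpha=1/2$; then $0<\alpha<\gamma$. If $r_{j+1}\leq r\leq r_j$, then
\begin{equation*}
\frac{p(B(x,r))}r\leq\frac4{\rho_0}N(x,r_j)\leq\frac8{\rho_0}\Bigl(\frac r{r_0}\Bigr)^\alpha\mathcal E(r_0).
\end{equation*}
Since $N(x,r_0)\leq p(\R^2)/r_0$, this is the desired estimate for $r\leq r_0$. For $r>r_0$ it is trivial.

\section{The elastic problem rewritten as a contact system}\label{sec:reduction}

It remains to deduce Theorem~\ref{thm:main}. We use three known facts about the homogeneous Lam\'e system in a bounded $C^\infty$ domain $\Omega'\subset\R^3$ and in the half-space.
\begin{itemize}
\item The map from boundary displacement to traction is a classical elliptic pseudodifferential operator of order one on $\partial\Omega'$. Its principal symbol at each point is that of the tangent half-space. See \cite{NU}.
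\item For the half-space, the inverse of this map is convolution with $K/(c\mu)$, acting on tangential and inward normal components. These are the formulas of Boussinesq and Cerruti \cite[Sections~3.2 and~3.6]{Joh}. In terms of the Poisson ratio $\nu$, we have $c=1/(1-\nu)$ and $\beta=(1-2\nu)/(2-2\nu)$.
\item The solution operator for the Dirichlet problem is bounded from $C^a(\partial\Omega')$ to $C^a(\overline{\Omega'})$ and from $H^{1/2+a}(\partial\Omega')$ to $H^{1+a}(\Omega')$, for $0<a<1$. See, for example, \cite{Jns}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal N$ be the sum of the four norms on the right side of the estimate. Choose a smooth domain $\Omega'\subset\Omega$ that coincides with $\Omega$ near $x_0$. Let $u_0\in H^2(\Omega')\cap H^1_0(\Omega')$ solve \eqref{eqn:lame} in $\Omega'$. Then $u-u_0$ solves the homogeneous system and has the same trace as $u$. The two tractions differ by an element of $H^{1/2}(\partial\Omega')$.

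Choose isothermal coordinates on $\Gamma$ near $x_0$, in which the metric is $\varpi^2|dx|^2$. Express tangent vectors in the orthonormal frame $\varpi^{-1}\partial_j$. Let $t$ be the image in $\R^2$ of the measure $(\tau,p)$, multiplied by a smooth nonnegative cutoff that equals $1$ near $x_0$. Its third component is nonnegative and lies in $H^{-1/2}$. So $t$ has finite energy, and its mass is at most $C\mathcal N$.

The density of $t$ is $\varpi^2$ times the traction, and the length of a covector is $\varpi^{-1}$ times its Euclidean length. Apply a parametrix for the displacement-to-traction map. By the first two facts, in a small coordinate disc $D$ about $x_0$,
\begin{equation}\label{eqn:parametrix}
c\mu\varpi\,(u_T,-u\cdot n)=Kt+R_0,\qquad\|R_0\|_{H^{3/2}(D)}\leq C\mathcal N.
\end{equation}
Indeed, $R_0$ consists of an operator of order $-2$ applied to $t\in H^{-1/2}$, an operator of order $-1$ applied to the traction of $u_0$, and terms that are smooth in $D$.

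In two dimensions, $H^{3/2}\subset C^{1/2}$. Conditions \eqref{eqn:signorini} and \eqref{eqn:coulomb} are unaffected when $v$ and $w$ are multiplied by the positive function $c\mu\varpi$. Hence $t$, $F$ and $R=R_0+c\mu\varpi(-g,\psi)$ form a contact system in $D$, with $[R]_\gamma\leq C\mathcal N$. By Theorem~\ref{thm:flat},
\begin{equation*}
|t|(B(x,r))\leq C\mathcal Nr^{1+\alpha}
\end{equation*}
for all $r>0$ and all $x$ near $x_0$.

Let $t_1$ be $t$ multiplied by a cutoff supported in that smaller neighborhood and equal to $1$ near $x_0$. If $|x-x'|=r$, then splitting the integral at $|y-x|=2r$ gives $|Kt_1(x)-Kt_1(x')|\leq C\mathcal Nr^\alpha$. Also,
\begin{equation*}
\iint\frac{d|t_1|(x)\,d|t_1|(y)}{|x-y|^{1+2a}}\leq C\mathcal N^2\qquad\text{for }a=\alpha/3,
\end{equation*}
so $t_1\in H^{-1/2+a}$. The potential $K(t-t_1)$ is smooth near $x_0$. By \eqref{eqn:parametrix}, the trace of $u$ lies in $C^a\cap H^{1/2+a}$ near $x_0$, with norm at most $C\mathcal N$.

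Finally, cut this trace off near $x_0$, and let $u_1$ solve the resulting homogeneous Dirichlet problem in $\Omega'$. By the third fact, $u_1\in C^a\cap H^{1+a}$. The same is true of $u_0\in H^2(\Omega')$. The difference $u-u_0-u_1$ solves the homogeneous system and has zero trace near $x_0$, so it is smooth there up to the boundary. All of the norms involved are at most $C\mathcal N$. This proves the theorem, with $a$ in place of $\alpha$.
\end{proof}

\begin{thebibliography}{NJH80}

\bibitem[AH96]{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.

\bibitem[And16]{And} J.~Andersson, \emph{Optimal regularity for the Signorini problem and its free boundary}, Invent. Math. \textbf{204} (2016), 1--82.

\bibitem[BI23]{BI} P.~Ballard and F.~Iurlano, \emph{Existence results for the time-incremental elastic contact problem with Coulomb friction in 2D}, arXiv:2303.16298.

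\bibitem[DL76]{DL} G.~Duvaut and J.-L. Lions, \emph{Inequalities in mechanics and physics}, Springer, 1976.

\bibitem[Eil00]{Eil} S.~Eilertsen, \emph{On weighted positivity and the Wiener regularity of a boundary point for the fractional Laplacian}, Ark. Mat. \textbf{38} (2000), 53--75.

\bibitem[EJ98]{EJ} C.~Eck and J.~Jaru\v{s}ek, \emph{Existence results for the static contact problem with Coulomb friction}, Math. Models Methods Appl. Sci. \textbf{8} (1998), 445--468.

\bibitem[EJK05]{EJK} C.~Eck, J.~Jaru\v{s}ek, and M.~Krbec, \emph{Unilateral contact problems: variational methods and existence theorems}, Chapman \& Hall/CRC, 2005.

\bibitem[Fic64]{Fic} G.~Fichera, \emph{Problemi elastostatici con vincoli unilaterali: il problema di Signorini con ambigue condizioni al contorno}, Atti Accad. Naz. Lincei Mem. (8) \textbf{7} (1964), 91--140.

\bibitem[Jar83]{Jar} J.~Jaru\v{s}ek, \emph{Contact problems with bounded friction. Coercive case}, Czechoslovak Math. J. \textbf{33} (1983), 237--261.

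\bibitem[Joh85]{Joh} K.~L. Johnson, \emph{Contact mechanics}, Cambridge University Press, 1985.

\bibitem[Joh96]{Jns} J.~Johnsen, \emph{Elliptic boundary problems and the Boutet de Monvel calculus in Besov and Triebel--Lizorkin spaces}, Math. Scand. \textbf{79} (1996), 25--85.

\bibitem[Kin81]{Kin} D.~Kinderlehrer, \emph{Remarks about Signorini's problem in linear elasticity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{8} (1981), 605--645.

\bibitem[LM07]{LM} G.~Luo and V.~G. Maz'ya, \emph{Weighted positivity of second order elliptic systems}, Potential Anal. \textbf{27} (2007), 251--270.

\bibitem[Maz02]{Maz} V.~G. Maz'ya, \emph{The Wiener test for higher order elliptic equations}, Duke Math. J. \textbf{115} (2002), 479--512.

\bibitem[NJH80]{NJH} J.~Ne\v{c}as, J.~Jaru\v{s}ek, and J.~Haslinger, \emph{On the solution of the variational inequality to the Signorini problem with small friction}, Boll. Un. Mat. Ital. B (5) \textbf{17} (1980), 796--811.

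\bibitem[NU95]{NU} G.~Nakamura and G.~Uhlmann, \emph{Inverse problems at the boundary for an elastic medium}, SIAM J. Math. Anal. \textbf{26} (1995), 263--279.

\bibitem[RS21]{RS} A.~R\"uland and W.~Shi, \emph{Higher regularity for the Signorini problem for the homogeneous, isotropic Lam\'e system}, arXiv:2101.00439.

\bibitem[Sch89]{Sch} R.~Schumann, \emph{Regularity for Signorini's problem in linear elasticity}, Manuscripta Math. \textbf{63} (1989), 255--291.

\bibitem[SW71]{SW} E.~M. Stein and G.~Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\bibitem[Vek62]{Vek} I.~N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\bibitem[Wid71]{Wid} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. \textbf{5} (1971), 299--308.

\end{thebibliography}

\end{document}
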